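\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\u}{\mathbf u}
\renewcommand{\j}{\mathbf j}
\newcommand{\f}{\mathbf f}
\newcommand{\g}{\mathbf g}
\newcommand{\na}{\nabla}
\newcommand{\om}{\Omega}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\Sn}{\mathbb S_{ns}}
\newcommand{\Sc}{\mathbb S_c}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wto}{\rightharpoonup}

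\begin{document}

\title[Stationary Cahn--Hilliard--Navier--Stokes equations]
{Stationary Cahn--Hilliard--Navier--Stokes equations with singular potential:
the isothermal endpoint and concentration-dependent pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct weak solutions of the stationary compressible
Cahn--Hilliard--Navier--Stokes system with Flory--Huggins potential and pressure
$(\ga-1)\rho^\ga+H(c)\rho$, in a bounded three-dimensional domain with no-slip
walls and arbitrary bounded forces. For a constant $H>0$ we obtain the whole range
$\ga\ge1$. In this case the problem reduces to a single fluid, and the endpoint
$\ga=1$ gives the existence of steady isothermal Navier--Stokes flows in three
dimensions for large data. For a variable $H\ge0$, where there is no such
reduction, we obtain $\ga\ge6/5$. Liang, Liu, Shuai and Wang required a constant
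$H$ and $\ga>5/3$, or $\ga>3/2$ for potential forces. The main new tool is a
cutoff, built from the stress of the solution, which yields a scale-invariant bound
for the pressure and the kinetic energy up to the wall.
\end{abstract}

\maketitle

\section{Introduction}

A steady flow of a compressible binary mixture with a diffuse interface in a bounded
domain $\om\subset\R^3$ is described by
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\div(\rho\u)=0,\\
&\div(\rho\u\otimes\u)+\na P=\div(\Sn+\Sc)+\rho\g_1+\g_2,\\
&\div(\rho\u c)=\Delta\mu,\\
&\rho\mu=\rho\,\partial_cf(\rho,c)-\Delta c .
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho\ge0$, the velocity $\u$, the concentration $c$
and the chemical potential $\mu$. The forces $\g_1,\g_2$ are given, and
\[
\Sn=\lambda_1(\na\u+\na\u^T)+\lambda_2\div\u\,\I,\qquad
\Sc=-\na c\otimes\na c+\tfrac12|\na c|^2\I,
\]
with $\lambda_1>0$ and $2\lambda_1+3\lambda_2\ge0$. The free energy is
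$f=\rho^{\ga-1}+H(c)\ln\rho+F(c)$, where
\[
F(c)=\frac{\theta_0}2\big((1+c)\ln(1+c)+(1-c)\ln(1-c)\big)-\frac{\theta_c}2c^2,
\qquad 0<\theta_0<\theta_c .
\]
Thus
\[
P=\rho^2\partial_\rho f=(\ga-1)\rho^\ga+H(c)\rho,\qquad
\rho\,\partial_cf=H'(c)\rho\ln\rho+\rho F'(c),
\]
where the last expression is read as $0$ on $\{\rho=0\}$. The value $\ga=1$
corresponds to an isothermal gas. We prescribe
\begin{equation}\label{bc}
\int_\om\rho=m_1,\quad\int_\om\rho c=m_2,\qquad
\u=0,\quad\partial_nc=\partial_n\mu=0\ \text{ on }\partial\om .
\end{equation}

The evolutionary model is due to Abels and Feireisl \cite{AF}, and Basari\'c and
Giorgini \cite{BG} solved it with the logarithmic potential. For the stationary
problem with a regular potential, Liang and Wang proved existence for $\ga>2$
\cite{LW} and then for $\ga>4/3$ \cite{LW2}. The singular potential was treated by
Liang, Liu, Shuai and Wang \cite{LLSW}. They assume that $\om$ is simply connected,
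that $H$ is a positive constant, and that $\ga>5/3$, or $\ga>3/2$ when
$\na\times\g_1=0$. They expect that the range of $\ga$ can be enlarged.

For a single fluid with no-slip walls, the steady theory begins with Lions
\cite{Lions}; see also \cite{NS}. Frehse, Steinhauer and Weigant \cite{FSW} reached
$\ga>4/3$. Plotnikov and Weigant \cite{PW} reached $\ga>1$, which Jiang and Zhou
\cite{JZ} had obtained for periodic flows. The isothermal case is known in two
dimensions; see \cite{FSW2} for steady flows and \cite{PW2,Yu} for unsteady ones.
For unsteady flows in three dimensions, the classical threshold $3/2$ of \cite{FNP}
was recently lowered to $4/3$ on the torus \cite{HPZ} and to $9/8$ in the whole
space \cite{LZ}. We know of no large-data existence theorem for steady isothermal
flows in three dimensions.

\begin{definition}[Weak solution]\label{def}
We call $(\rho,\u,\mu,c)$ a weak solution of \eqref{sys}--\eqref{bc} if, for some
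$\theta>0$ and $p>1$,
\[
0\le\rho\in L^{\ga+\theta}(\om),\quad\u\in H^1_0(\om),\quad\mu\in H^1(\om),\quad
c\in W^{2,p}(\om),
\]
the functions $\rho\u$, $\rho\mu$, $\rho\partial_cf$ are in $L^1(\om)$,
$\rho|\u|^2\in L^1_{loc}(\om)$, and the following hold.
\begin{enumerate}
\item $|c|\le1$ a.e.\ in $\om$, and $|c|<1$ a.e.\ on $\{\rho>0\}$.
\item After extension by zero, $\div(\rho\u)=0$ and
\begin{equation}\label{ren}
\div(b(\rho)\u)+(\rho b'(\rho)-b(\rho))\div\u=0\quad\text{in }\mathcal D'(\R^3)
\end{equation}
for every $b\in C^1[0,\infty)$ that is constant near infinity.
\item The momentum equation holds in $\mathcal D'(\om)$, and for all
$\phi\in C^\infty(\overline\om)$,
\[
\int_\om(\rho c\u-\na\mu)\cdot\na\phi=0,\qquad
\int_\om(\rho\mu-\rho\partial_cf)\phi=\int_\om\na c\cdot\na\phi .
\]
\item The two mass constraints hold, and
\begin{equation}\label{en}
\int_\om\big(\lambda_1|\na\u|^2+(\lambda_1+\lambda_2)(\div\u)^2+|\na\mu|^2\big)
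\le\int_\om(\rho\g_1+\g_2)\cdot\u .
\end{equation}
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let $\om\subset\R^3$ be a bounded domain of class $C^2$, let
$\g_1,\g_2\in L^\infty(\om)$, and let $|m_2|<m_1$. Assume that either
\begin{enumerate}
\item[(I)] $H$ is a positive constant and $\ga\ge1$, or
\item[(II)] $0\le H\in C^1([-1,1])$ and $\ga\ge6/5$.
\end{enumerate}
Then \eqref{sys}--\eqref{bc} has a weak solution. In case {\rm(I)} it has
$c\equiv m_2/m_1$, and $\rho|\u|^2\in L^s(\om)$ for some $s>1$. In case {\rm(II)}
one can take $p>2\ga/(\ga+1)$.
\end{theorem}

Case (I) with $\ga=1$ contains the following result for a single fluid.

\begin{theorem}\label{iso}
Let $\om$, $\g_1$, $\g_2$ be as above and let $H,m_1>0$. The problem
\[
\div(\rho\u)=0,\qquad\div(\rho\u\otimes\u)+H\na\rho=\div\Sn+\rho\g_1+\g_2,\qquad
\int_\om\rho=m_1
\]
has a renormalized weak solution with $\rho\ge0$, $\u\in H_0^1(\om)$ and
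$\rho,\rho|\u|^2\in L^s(\om)$ for some $s>1$. It satisfies \eqref{en} without the
term $|\na\mu|^2$.
\end{theorem}

\begin{remark}
If $H$ is constant, then $c=m_2/m_1$ and $\mu=F'(c)$ solve the last two equations of
\eqref{sys} for every flow. So case (I), like the theorem of \cite{LLSW}, is in
substance a statement about one fluid. For $\ga>1$ it is essentially the theorem of
\cite{PW} with a linear term added to the pressure. What is new in case (I) is the
endpoint $\ga=1$. In case (II) the reduction is not available: a constant $c$ with
$H'(c)\ne0$ forces $\rho$ to be constant on $\{\rho>0\}$. The range $\ga\ge6/5$ also
goes beyond the range $\ga>4/3$ known for regular potentials \cite{LW2}, where,
however, no sign condition is imposed on $H$.
\end{remark}

\begin{remark}
The definition in \cite{LLSW} asks for $p>6/5$. Our solutions have this regularity
in case (I), and in case (II) when $\ga\ge3/2$. Hence Theorem \ref{main} contains the
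theorem of \cite{LLSW}. We do not settle the case of a variable $H$ with
$1\le\ga<6/5$. There our estimates do not control $\rho|\u|$ near the wall.
\end{remark}

\noindent{\bf Outline of the proof and key ideas.}
As in \cite{LW,LLSW}, we use artificial diffusion and artificial pressure. The
uniform estimates rest on four arguments.

First, the third equation of \eqref{sys} formally gives $\int\na\mu\cdot\na c=0$.
This bounds $\sqrt\rho\,(\mu-F'(c))$ in $L^2$ in terms of $\int\rho\ln^2\rho$ alone,
and makes the capillary stress a term of low order.

Second, a monotone Lipschitz test field gives higher integrability of the pressure
from an $L^1$ bound on the kinetic energy. This idea goes back to Serre's
compensated integrability \cite{Serre}. Hong, Peng and Zhu \cite{HPZ} made it
compatible with viscosity by capping the Hessian of a transport potential. We use a
stationary version, with a short construction from a Monge--Amp\`ere equation.

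Third, in case (I) we prove that $r^{-1}\int_{B_r}(P+\rho|\u|^2)$ is controlled on
all interior balls, with no weight at the wall. The corresponding estimate in
\cite{PW} carries a power of the distance $d$ to the wall. We cut off instead where
the local average of $P+\rho|\u|^2$ is of order $1/d$. Where the dissipation is
small, this transition layer is nearly parallel to the wall, and the pressure on it
has a sign. The rest of the layer is paid for by the dissipation. The local
estimates behind this step use the weighted test fields of \cite{PW}.

Fourth, in case (II) we control the kinetic energy by slicing with planes. Integrals
over hyperplanes were used for a related purpose in \cite{PW2}. In both cases, the
compactness of the density follows the method of Lions and Feireisl
\cite{Lions,FNP}, with a dominated convergence argument at $\ga=1$.

Section 2 introduces the approximate system. Section 3 solves it and removes the
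diffusion. Section 4 contains the uniform estimates, and Section 5 the proof of the
theorems. Two lemmas are proved in the Appendix.

\smallskip\noindent{\bf Notation.}
We write $\int=\int_\om$, $\|\cdot\|_p=\|\cdot\|_{L^p(\om)}$,
$(v)_\om=|\om|^{-1}\int v$ and $\f=\rho\g_1+\g_2$. An overline denotes a weak limit.
We use freely the $L^p$ theory of the Neumann and Lam\'e problems, the Bogovskii
operator (see \cite{NS} for both), Hardy's inequality, and the Gagliardo--Nirenberg
inequality
\begin{equation}\label{GN}
\|\na c\|_{2p}^2\le C\|c\|_\infty\|c\|_{W^{2,p}} .
\end{equation}

\section{Regularization and Approximate System}

Put $\rho_0=m_1/|\om|$, $c_0=m_2/m_1$ and $\beta=2\ga+4$. Let $0<\de<1$ and
$0<\eps<1-|c_0|$, and set $P_\de=P+\de\rho^\beta$. Let $F_\eps'$ equal $F'$ on
$[-1+\eps,1-\eps]$, continued by constants. It is bounded and Lipschitz, and
$F_\eps''\ge-\theta_c\mathbf 1_{(-1,1)}$. We also continue each of the functions $H$
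and $H'$ by constants outside $[-1,1]$. The relation between them is used only after
$|c|\le1$ has been proved.

With the mass flux $\j=\rho\u-\eps\na\rho$, the approximate system is
\begin{equation}\label{app}
\left\{\begin{aligned}
&\div\j=\eps(\rho_0-\rho),\\
&\div(\u\otimes\j)+\eps\rho\u+\na P_\de=\div(\Sn+\Sc)+\f,\\
&\div(c\j)+\eps(\rho c-\rho_0c_0)=\Delta\mu,\\
&-\Delta c=\rho(\mu-F'_\eps(c))-H'(c)\rho\ln\rho,
\end{aligned}\right.
\end{equation}
with $\u=0$ and $\partial_n\rho=\partial_n\mu=\partial_nc=0$ on $\partial\om$.
Integrating the first and third equations gives the two mass constraints. By the
first equation,
\begin{equation}\label{skew}
\div(v\j)+\eps\rho v=\j\cdot\na v+\eps\rho_0v,\qquad
\int(\j\cdot\na v+\eps\rho_0v)v=\frac\eps2\int(\rho+\rho_0)v^2
\end{equation}
for every $v\in H^1(\om)$. Testing the third equation with $c-c_0$ therefore gives
\begin{equation}\label{orth}
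\int\na\mu\cdot\na c=-\frac\eps2\int(\rho+\rho_0)(c-c_0)^2\le0 .
\end{equation}
The first equation also implies
\begin{equation}\label{mono}
\int b(\rho)\div\u\le0\quad\text{for every nondecreasing }b\in C^1[0,\infty).
\end{equation}
Indeed, testing it with $L'(\rho)$ for a convex $L\in C^2[0,\infty)$ gives
\[
\int(\rho L'(\rho)-L(\rho))\div\u
=\eps\int(\rho_0-\rho)(L'(\rho)-L'(\rho_0))-\eps\int L''(\rho)|\na\rho|^2\le0 .
\]
Take $L''(z)=b'(z)/(z+\eta)$ and let $\eta\to0$.

\begin{lemma}\label{phase}
Let $0\le\rho\in L^\infty$ have mass $m_1$, and put
$\mathcal L(\rho)=1+\int\rho\ln^2\rho$. Let $\sigma\in[0,1]$, $\mu\in H^1$ and
$c\in H^2$ satisfy $\partial_nc=0$, $\int\na\mu\cdot\na c\le0$ and
\[
-\Delta c=\rho z-\sigma H'(c)\rho\ln\rho,\qquad z=\mu-\sigma F_\eps'(c).
\]
Then, with $C$ independent of $\eps$, $\de$ and $\sigma$,
\begin{equation}\label{ph}
\int\rho z^2\le C\mathcal L(\rho),\qquad
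\|\Delta c\|_{2r/(r+1)}^2\le C\|\rho\|_r\,\mathcal L(\rho)\quad(r\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Testing with $\max\{-1,\min\{c,1\}\}$ gives
$\int_{\{|c|<1\}}|\na c|^2\le\|\Delta c\|_1$. Testing with $z$ then gives
\[
\int\rho z^2-\sigma\int H'(c)z\rho\ln\rho
=\int\na c\cdot\na\mu-\sigma\int F_\eps''(c)|\na c|^2
\le C\int\rho(|z|+|\ln\rho|).
\]
Young's inequality yields the first bound. The second follows from the first, the
equation and H\"older's inequality.
\end{proof}

\section{Approximate System \eqref{app}}

\subsection{Existence of solutions}

\begin{theorem}\label{epsthm}
System \eqref{app} has a solution in $W^{2,4}(\om)$ with $\rho\ge0$ and
\begin{equation}\label{epsb}
\|\rho\|_{2\beta}+\|\na\u\|_2+\|\j\|_3+\|\na\mu\|_2+\|c\|_{W^{2,12/7}}
+\sqrt\eps\,\|\na\rho\|_2\le C(\de).
\end{equation}
In case {\rm(I)} it can be chosen with $c=c_0$ and $\mu=F'(c_0)$.
\end{theorem}

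\begin{proof}
In case (I) we fix $c$ and $\mu$ as stated and omit them from the following
argument.

{\it Step 1. The fixed point map.}
Let $\mathcal W$ be the space of pairs $(\mathbf v,\tilde c)$ in $C^1(\overline\om)$
with $\mathbf v=0$ on $\partial\om$, and let $\sigma\in[0,1]$. The first equation of
\eqref{app} with velocity $\mathbf v$ has a unique solution $\rho\in W^{2,4}$. It is
nonnegative, has mass $m_1$, and is bounded in terms of $\eps$ and
$\|\mathbf v\|_{C^1}$; see \cite[Chapter 4]{NS}. Put
$\j=\rho\mathbf v-\eps\na\rho$ and $c'=c_0+\tilde c$, and solve the linear Neumann
system
\[
\j\cdot\na\hat c+\eps\rho_0\hat c=\Delta\mu,\qquad
-\Delta\hat c-\rho\mu=-\sigma\big(\rho F_\eps'(c')+H'(c')\rho\ln\rho\big).
\]
Its operator is Fredholm of index zero from $W^{2,4}$ (with Neumann conditions) to
$L^4$. For a solution of the homogeneous system, \eqref{skew} gives
\[
\int\rho\mu^2=\int\na\hat c\cdot\na\mu=-\frac\eps2\int(\rho+\rho_0)\hat c^2 .
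\]
So $\hat c=0$, $\mu$ is constant, and then $\mu=0$. The operator is thus invertible.
When $\mathbf v$ runs through a bounded set, $(\rho,\j)$ is precompact in
$C(\overline\om)$, and the same argument applies to its limit points. Hence the
inverses are uniformly bounded. Finally, let $\u\in W^{2,4}\cap H_0^1$ solve
\[
\div\Sn(\u)=\sigma\big(\j\cdot\na\mathbf v+\eps\rho_0\mathbf v+\na P_\de(\rho,c')
+\Delta\hat c\,\na\hat c-\f\big).
\]
The map $(\mathbf v,\tilde c,\sigma)\mapsto(\u,\hat c)$ sends bounded sets to bounded
sets of $W^{2,4}$, so it is compact into $\mathcal W$. It is continuous, by this
compactness and the uniqueness at each stage. It vanishes for $\sigma=0$. By the
Leray--Schauder theorem \cite[Theorem 11.6]{GT}, it suffices to bound its fixed
points for $0<\sigma\le1$. Since $\div\Sc=-\Delta c\,\na c$, a fixed point with
$\sigma=1$ gives a solution of \eqref{app}, with $c=c_0+\hat c$.

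{\it Step 2. Bounds independent of $\eps$ and $\sigma$.}
Let $R=1+\|\rho\|_{2\beta}$. At a fixed point, \eqref{orth}, \eqref{mono} and Lemma
\ref{phase} apply. Since $\mathcal L(\rho)\le CR$, we have
\[
\|\Sc\|_2\le C\|\na c\|_4^2\le C\|\Delta c\|_{12/7}^2\le CR^2 .
\]
Test the momentum equation with $\u$, and use \eqref{skew} and \eqref{mono} with
$b(\rho)=\rho^\beta$. This gives
\[
\|\na\u\|_2\le C\sigma(\|P\|_2+\|\Sc\|_2+\|\f\|_2)\le C\sigma R^{\ga+1}.
\]
The function $\eps(\rho-\rho_0)$ solves the Neumann problem for $1-\Delta$ with
right side $-\div(\rho\u)$. Hence $\|\j\|_3\le C\|\rho\u\|_3\le CR^{\ga+2}$. Now
test the momentum equation with the Bogovskii field whose divergence is
$\rho^\beta-(\rho^\beta)_\om$, and divide by $\sigma$:
\[
\de\|\rho^\beta-(\rho^\beta)_\om\|_2\le
C\big(R^{\ga+1}+(\|\j\|_3+R)\|\u\|_6\big)\le CR^{2\ga+3}=CR^{\beta-1}.
\]
Interpolation with the mass gives $(\rho^\beta)_\om\le CR^{\beta-\eta}$ for some
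$\eta>0$. Therefore $R\le C(\de)$. The oscillation of $c$ is bounded by
$C\|\Delta c\|_{12/7}$, and $\int\rho c=m_2$, so $c$ is bounded in $W^{2,12/7}$.
Testing the third equation with $\mu-(\mu)_\om$ and the first with $\rho$ completes
\eqref{epsb}.

{\it Step 3. Bounds for fixed $\eps$.}
As $2\beta\ge12$, $\rho\u$ is bounded in $L^4$. So $\rho$ is bounded in
$W^{1,4}\subset L^\infty$, and then in $W^{1,6}$. Since $F_\eps'$ is bounded,
\eqref{ph} bounds $\int\rho|\mu|$. Hence $\mu$ is bounded in $H^1$ and $c$ in
$W^{2,6}$. The right side of the Lam\'e system is now $\sigma\j\cdot\na\u$ plus terms
bounded in $L^6$, and $\j$ is bounded in $L^6$. This bounds $\u$ successively in
$W^{2,3/2}$, $W^{2,2}$, $W^{2,3}$ and $W^{2,4}$.
\end{proof}

\subsection{The $\eps$-limit}

We call \emph{$\de$-system} the problem \eqref{sys}--\eqref{bc} with $P_\de$ in place
of $P$. Its solutions will satisfy
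\begin{equation}\label{ph2}
\int\rho(\mu-F'(c))^2\le C\mathcal L(\rho),\qquad
\|\Delta c\|_{2r/(r+1)}^2\le C\|\rho\|_r\,\mathcal L(\rho),
\end{equation}
with $C$ independent of $\de$. The next lemma serves for both limits. It is proved
in the Appendix.

\begin{lemma}\label{comp}
Let $(\rho_n,\u_n,\mu_n,c_n)$ be either
\begin{enumerate}
\item[(a)] the solutions of Theorem \ref{epsthm}, with $\de$ fixed and
$\eps_n\to0$, or
\item[(b)] weak solutions of the $\de_n$-systems satisfying \eqref{ph2}, with
$\de_n\to0$; here we put $\j_n=\rho_n\u_n$.
\end{enumerate}
In case {\rm(I)} assume that $c_n=c_0$. Let $P_n$ be the corresponding pressures,
including the artificial term. Suppose that for some $s\in(1,2]$,
\begin{equation}\label{hyp}
\begin{gathered}
\|\na\u_n\|_2+\|\na\mu_n\|_2+\|c_n\|_\infty+\|c_n\|_{W^{2,s}}+\|P_n\|_s
+\|\rho_n\u_n\|_s\le C,\\
\u_n\otimes\j_n\ \text{ is bounded in }L^s_{loc}(\om).
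\end{gathered}
\end{equation}
Then, along a subsequence, $\rho_n\to\rho$ and $\rho_n\u_n\to\rho\u$ in $L^1$, and
$(\u_n,\mu_n,c_n)\wto(\u,\mu,c)$ in $H^1$. The limit satisfies \eqref{ph2} and all
of Definition \ref{def} except possibly \eqref{en}. The limiting pressure is $P_\de$
in {\rm(a)} and $P$ in {\rm(b)}.
\end{lemma}

We also record a consequence of \eqref{ren}:
\begin{equation}\label{zero}
\int b(\rho)\div\u=0\quad\text{if }b\in C[0,\infty),\ b(0)=0,\ b(\rho)\in L^2 .
\end{equation}
If $b$ has compact support in $(0,\infty)$, apply \eqref{ren} to
$B(z)=-z\int_z^\infty b(t)t^{-2}dt$, for which $zB'-B=b$, and integrate over $\R^3$.
The general case follows by dominated convergence.

\begin{theorem}\label{dethm}
For each $\de\in(0,1)$ the $\de$-system has a weak solution with
$\rho\in L^{2\beta}$ and $c\in W^{2,12/7}$ that satisfies \eqref{ph2}. In case
{\rm(I)}, $c=c_0$ and $\mu=F'(c_0)$.
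\end{theorem}

\begin{proof}
By \eqref{epsb}, Lemma \ref{comp}(a) applies, and only \eqref{en} remains. All the
stresses are in $L^2$, so we may test the momentum equation with $\u$. We have
$\rho\u\in L^4$, and $\int\rho\u\cdot\na v=0$ for all $v\in W^{1,4/3}$. Hence the
convective term vanishes. The terms $\de\rho^\beta$ and $(\ga-1)\rho^\ga$ contribute
nothing, by \eqref{zero}. Approximating $z\ln z$ in \eqref{ren} gives
$\div(\u\rho\ln\rho)+\rho\div\u=0$ in $\R^3$. Testing this with $H(c)\in W^{1,4}$,
we get
\[
\int H(c)\rho\div\u=\int H'(c)\rho\ln\rho\;\u\cdot\na c .
\]
Since $-\int\Sc:\na\u=-\int\Delta c\;\u\cdot\na c$, it follows that
\[
\int\Sn:\na\u=\int\f\cdot\u+\int\rho(\mu-F'(c))\,\u\cdot\na c .
\]
Here $\rho\mu,\rho F'(c)\in L^{12/7}$ and $\u\cdot\na c\in L^{12/5}$. We have
$\int\rho F_\eps'(c)\u\cdot\na c=0$ for every $\eps$, so
$\int\rho F'(c)\u\cdot\na c=0$ by dominated convergence. Finally,
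$\int\rho\mu\u\cdot\na c=-\int\rho c\u\cdot\na\mu=-\int|\na\mu|^2$. Thus \eqref{en}
holds with equality.
\end{proof}

\section{Uniform in $\de$ Estimates}

In this section $(\rho,\u,\mu,c)$ is the solution of Theorem \ref{dethm}, and all
constants are independent of $\de$.

\begin{proposition}\label{unif}
The bounds \eqref{hyp} hold for some $s>1$, uniformly in $\de$. In case {\rm(I)},
$\rho|\u|^2$ is bounded in $L^s(\om)$.
\end{proposition}

Put
\[
\T=\rho\u\otimes\u+P_\de\I,\qquad E=\operatorname{tr}\T=\rho|\u|^2+3P_\de,\qquad
\Sigma=\Sn+\Sc .
\]
The matrix $\T$ is nonnegative, and $\T,\Sigma\in L^2$ for each $\de$. So
\begin{equation}\label{mom}
\int\T:\na\Phi=\int\Sigma:\na\Phi-\int\f\cdot\Phi\qquad\text{for all }
\Phi\in H_0^1(\om;\R^3).
\end{equation}
We shall use $\|\f\|_1\le C$ and, for vectors $\xi$,
\begin{equation}\label{CS}
|\T\xi|\le(\T\xi\cdot\xi)^{1/2}E^{1/2}.
\end{equation}
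Fix $d\in C^2(\overline\om)$ and $d_0\in(0,1)$ such that $|\na d|\le1$,
$C^{-1}\operatorname{dist}(\cdot,\partial\om)\le d\le
\operatorname{dist}(\cdot,\partial\om)$, and $d$ equals the distance on
$\{d\le d_0\}$. Let $\alpha=0$ in case (I) and $\alpha=7/10$ in case (II). Define
\[
A=\|\na\u\|_2+\|\na\mu\|_2,\qquad K=\int d^\alpha\rho|\u|^2,\qquad
Y=1+A^2+K+\int P_\de .
\]
Our aim is to show that $Y\le C$. By \eqref{en},
\begin{equation}\label{A}
A^2\le C+C\int\rho|\u| .
\end{equation}

In case (I), $\Sc=0$. In case (II), $\int\rho^{6/5}\le CY$, and interpolation with
the mass gives
\begin{equation}\label{int}
\int\rho^{1+t}\le CY^{5t}\quad(0\le t\le1/5).
\end{equation}
In particular $\mathcal L(\rho)\le CY^{1/6}$. By \eqref{ph2} with $r=6/5$, by
$|c|\le1$ and by \eqref{GN}, we obtain in both cases
\begin{equation}\label{Sig}
\|c\|_{W^{2,12/11}}+\|\Sigma\|_{12/11}\le CY^{1/2}.
\end{equation}

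\subsection{The pressure}

The following lemma is proved in the Appendix.

\begin{lemma}\label{MA}
Let $G\subset B_R$ be a compact set of positive measure. There is a smooth field
$\Phi$ on $\overline B_R$, with symmetric gradient, such that
\[
0\le\na\Phi\le\I,\qquad\div\Phi\ge\tfrac12\ \text{ on }G,\qquad
|\Phi|\le C|G|^{1/3}.
\]
\end{lemma}

\begin{lemma}\label{press}
For $0<h\le d_0$,
\begin{equation}\label{N}
N_h:=\int_{\{d<h\}}\big(P_\de+\rho(\u\cdot\na d)^2\big)
\le Ch^{1-\alpha}Y+Ch^{1/12}Y^{1/2}.
\end{equation}
Moreover, with $s_0=1+10^{-3}$,
\begin{equation}\label{Ps}
\|P_\de\|_{s_0}\le CY,\qquad Y\le C(1+A^2+K).
\end{equation}
\end{lemma}

\begin{proof}
Use $\min\{d,h\}\na d$ in \eqref{mom}. Its gradient is
$\mathbf 1_{\{d<h\}}\na d\otimes\na d+\min\{d,h\}\na^2d$, and
$\min\{d,h\}\le h^{1-\alpha}d^\alpha$. With \eqref{Sig} this gives \eqref{N}.

Fix $B_R\supset\om$. For a compact $G\subset\om$ take $\Phi$ from Lemma \ref{MA}.
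By the divergence theorem,
\[
\|\na\Phi\|_{12}^{12}\le C\int_{B_R}\div\Phi\le C|G|^{1/3}.
\]
We have $\T:\na\Phi\ge P_\de\div\Phi\ge0$ and $\int dE\le CY$. Using $d^2\Phi$ in
\eqref{mom}, we therefore get $\int_Gd^2P_\de\le C|G|^{1/36}Y$. Combine this with
\eqref{N} for $h=d_0(|G|/|\om|)^{1/75}$:
\begin{equation}\label{PG}
\int_GP_\de\le C\big(h^{-2}|G|^{1/36}+h^{1/12}\big)Y\le C|G|^{1/900}Y .
\end{equation}
By inner regularity, \eqref{PG} holds for every measurable $G$. It is a weak
$L^{900/899}$ bound, so it implies the first part of \eqref{Ps}. For $G=\{\rho>M\}$
it gives $\int P_\de\le C(M)+CM^{-1/900}Y$. A large $M$ yields the second part.
\end{proof}

\subsection{Constant $H$}

Here $\Sigma=\Sn$, $\rho\le P_\de/H$ and $\int E\le3Y$. Put
\[
e=|\na\u|^2+d^{-2}|\u|^2+|\f| .
\]
By Hardy's inequality, $\int e\le CY$. Let $\mathcal Ig=|\cdot|^{-2}*g$. For a weight
$w\ge0$,
\begin{equation}\label{Schur}
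\int_{\R^3}(\mathcal Ig)^2w\le C\|g\|_{L^2(\R^3)}^2
\sup_{y\in\operatorname{supp}w}\int_{\R^3}\frac{w(x)}{|x-y|}\,dx .
\end{equation}
This is Schur's test: for $\mathcal I:L^2\to L^2(w)$, the operator
$\mathcal I\mathcal I^*$ has kernel $C|x-y|^{-1}$.

Let $a=1/100$. Fix a smooth radial function $\varphi$ of integral one, positive in
$B_a$ and zero outside. Define
\[
\av g(x)=\int g(x+d(x)z)\varphi(z)\,dz,\qquad\tau=d\av E\in C^1(\om).
\]
The next lemma says that the stress is almost a constant pressure wherever the
dissipation is small.

\begin{lemma}\label{flat}
There is $\omega_0>0$ with the following property. If $0<\omega\le\omega_0$,
$\tau(x)\le2$ and $\int_{B(x,d(x)/4)}e\le\omega d(x)$, then at the point $x$,
\[
d\av{\rho|\u|^2+|\Sigma|}+|d\na\tau-\tau\na d|\le C\sqrt\omega .
\]
\end{lemma}

\begin{proof}
Let $r=d(x)/8$ and map $B(x,2r)$ onto $B_2$. Keep the values of $\u$, multiply
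$\rho,P_\de,\Sigma$ by $r$, and multiply $\f$ by $r^2$. This preserves \eqref{mom}
and the inequality $\rho\le P_\de/H$. In the new variables,
\[
\int_{B_2}(|\na\u|^2+|\u|^2+|\Sigma|^2+|\f|)\le C\omega,\qquad
\int\tilde\varphi E\le1,
\]
where $\tilde\varphi(y)=8^{-3}\varphi(y/8)$ is supported in $B_1$. By Fubini's
theorem there is $t\in(1,2)$ such that, with $\zeta(y)=t^2-|y|^2$, the function
$g=\zeta^{-2/5}|\na\u|\mathbf 1_{B_t}$ satisfies $\|g\|_{L^2}^2\le C\omega$. Put
$X=1+\int_{B_t}E$.

The field $\zeta^{3/5}\na\zeta$ belongs to $H_0^1(B_t)$. Using it in \eqref{mom}
gives
\begin{equation}\label{w1}
\int_{B_t}\zeta^{-2/5}\big(P_\de+\T\na\zeta\cdot\na\zeta\big)\le CX .
\end{equation}
Next use $\zeta^{4/5}(y-y_0)/|y-y_0|$, which is bounded in $H_0^1(B_t)$ uniformly in
$y_0$. We have $\T:\na\frac{y-y_0}{|y-y_0|}\ge2P_\de/|y-y_0|$. By \eqref{CS} and
\eqref{w1}, $\int_{B_t}\zeta^{-1/5}|\T\na\zeta|\le CX$. Therefore
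\begin{equation}\label{w2}
\sup_{y_0}\int_{B_t}\frac{\zeta^{4/5}P_\de}{|y-y_0|}\,dy\le CX .
\end{equation}
For a.e.\ $y\in B_t$, the potential estimate \cite[Lemma 7.16]{GT} gives
\[
|\u(y)|\le C\sqrt\omega+C\int\zeta(y')^{2/5}g(y')|y-y'|^{-2}dy' .
\]
If $|y-y'|\le\zeta(y)$, then $\zeta(y')\le5\zeta(y)$. Otherwise
$\zeta(y')\le5|y-y'|$, and we apply the Cauchy--Schwarz inequality with
$\int_{|z|>\zeta}|z|^{-16/5}dz=C\zeta^{-1/5}$. Hence
\[
|\u|\le C\zeta^{2/5}\mathcal Ig+C\sqrt\omega\,\zeta^{-1/10}\quad\text{in }B_t .
\]
By \eqref{Schur}, \eqref{w1} and \eqref{w2}, we get
$\int_{B_t}\rho|\u|^2\le C\omega X$.

Now use in \eqref{mom} the radial Lipschitz field that vanishes on $\partial B_t$ and
has divergence $1-|B_t|\tilde\varphi$. We find
$\int_{B_t}P_\de\le C+C\int_{B_t}\rho|\u|^2$. Thus $X\le C+C\omega X$. For small
$\omega$ we conclude that $X\le C$ and $\int_{B_1}\rho|\u|^2\le C\omega$. This proves
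the bound on the first term in the lemma. By \eqref{mom}, it also gives
\begin{equation}\label{w3}
\Big|\int E\div\Psi\Big|\le C\sqrt\omega\,\|\Psi\|_{C^1}\quad\text{for }
\Psi\in C_c^1(B_1;\R^3).
\end{equation}
In the original variables, differentiation of the kernel gives
\[
(d\,\partial_i\tau-\tau\partial_id)(x)=-d(x)\int E(x+d(x)z)
\div_z\big[(\mathbf e_i+z\,\partial_id(x))\varphi(z)\big]dz .
\]
This is $O(\sqrt\omega)$ by \eqref{w3}.
\end{proof}

We come to the main estimate of the paper.

\begin{lemma}\label{Morrey}
For all $x_0\in\om$ and $0<r\le d(x_0)/4$,
\begin{equation}\label{M}
\int_{B(x_0,r)}E\le CYr .
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1. The cutoff.} Define
\[
\chi_0=\min\{1,(\tau-1)_+\},\qquad
\chi(x)=\sup_{y\in\om}\Big\{\chi_0(y)-\frac{10|x-y|}{d(y)}\Big\}.
\]
Then $\chi_0\le\chi\le1$. Only points $y$ with $|x-y|\le d(y)/10$ matter in the
supremum, and these satisfy $|x-y|\le d(x)/9$. Hence $\chi$ is locally Lipschitz and
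$|\na\chi|\le C/d$. Also
\begin{equation}\label{light}
\av E\le2/d\quad\text{a.e.\ on }\{\na\chi\ne0\},
\end{equation}
because $\chi<1$ implies $\tau<2$. If $\chi(x)>0$, then $\tau(y)>1$ for some such
$y$, so the maximal function of $E$ at $x$ is at least $1/(Cd(x))$. Since
$E\in L^2$, we have $\int_{\{\chi>0\}}d^{-2}<\infty$. Thus $\chi/d$ and $\na\chi$ are
in $L^2$, and $\chi\in H_0^1(\om)$. The $L^2$ norm of $E$ is used only in this
qualitative way.

For $|z|\le a$, the map $X_z(x)=x+d(x)z$ is a $C^1$ diffeomorphism of $\om$, with
derivative uniformly close to $\I$. Put
\[
\psi=\int\chi\circ X_z^{-1}\,\varphi(z)\,dz\in H_0^1(\om),\qquad0\le\psi\le1 .
\]
For $V\in L^2(\om;\R^3)$, a change of variables gives
\begin{equation}\label{cov}
\int V\cdot\na\psi=\int_\om\!\int V(X_z(x))\cdot\xi_z(x)\,\varphi(z)\,dz\,dx,
\end{equation}
where $\xi_z=(1+z\cdot\na d)\na\chi-(z\cdot\na\chi)\na d$. Note that
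$|\xi_z-\na\chi|\le2a|\na\chi|$.

{\it Step 2. Good points.}
Let $\omega$ and $d_1$ be small constants, to be fixed in Step 3. Let $\mathcal G$ be
the set of points $x$ with
\[
d(x)<d_1,\qquad\int_{B(x,d(x)/2)}e\le\tfrac12\omega d(x).
\]
By Fubini's theorem,
\begin{equation}\label{bad}
\int_{\om\setminus\mathcal G}d^{-2}\le
C+C\int_\om d(x)^{-3}\int_{B(x,d(x)/2)}e\,dy\,dx\le CY .
\end{equation}
Let $x\in\mathcal G$. Lemma \ref{flat} applies at every $y$ with $|y-x|\le d(x)/9$
and $\tau(y)\le2$. So $|\na\chi_0|\le3/d$ a.e.\ in that ball, if $\omega$ is small.
It follows that $\chi_0(y)-\chi_0(x)\le10|x-y|/d(y)$ whenever $|x-y|\le d(y)/10$.
Hence $\chi=\chi_0$ on $\mathcal G$. At a.e.\ point of
$\mathcal G\cap\{\na\chi\ne0\}$ we therefore have $1<\tau<2$ and
\begin{equation}\label{good}
\na\chi=\frac\tau d\big(\na d+O(\sqrt\omega)\big),\qquad
\av{\rho|\u|^2+|\Sigma|}\le\frac{C\sqrt\omega}d,\qquad
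\av{P_\de}\ge\frac{1-C\sqrt\omega}{3d}.
\end{equation}

{\it Step 3. The force on the transition layer.}
Use $\psi\na d$ in \eqref{mom}. Since $\na^2d$ is bounded,
$\int(\T-\Sigma)\na d\cdot\na\psi\le CY$. By \eqref{cov}, this reads $\int Q\le CY$,
where
\[
Q(x)=\int\big[(\T-\Sigma)\na d\big](X_z(x))\cdot\xi_z(x)\,\varphi(z)\,dz .
\]
On $\mathcal G$ we have $|\na d|=1$ and $|\na d\circ X_z-\na d|\le Cd_1$. For small
$\omega$ and $d_1$, \eqref{good} gives $(\na d\circ X_z)\cdot\xi_z\ge|\na\chi|/2$,
and then
\[
Q\ge\Big(\frac12\av{P_\de}-C\av{\rho|\u|^2+|\Sigma|}\Big)|\na\chi|
\ge\frac{|\na\chi|}{8d}\quad\text{a.e.\ on }\mathcal G .
\]
This fixes $\omega$ and $d_1$, independently of $\de$. Outside $\mathcal G$,
\eqref{light} and $|\na\chi|\le C/d$ give
\[
|Q|+\frac{|\na\chi|}d\le C\big(d^{-2}+\av{|\Sigma|^2}\big).
\]
Since $\int\av{|\Sigma|^2}\le CA^2$, we conclude from \eqref{bad} that
$\int|\na\chi|/d\le CY$. By \eqref{cov} and \eqref{light},
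\begin{equation}\label{psi}
\int(E+|\Sigma|)|\na\psi|\le2\int\av{E+|\Sigma|}|\na\chi|
\le C\int\Big(\frac{|\na\chi|}d+\av{|\Sigma|^2}\Big)\le CY .
\end{equation}

{\it Step 4. Conclusion.}
The field $\Phi_r=(x-x_0)/\max\{r,|x-x_0|\}$ satisfies $|\Phi_r|\le1$,
$\|\na\Phi_r\|_2\le C$ and $\na\Phi_r\ge r^{-1}\mathbf 1_{B(x_0,r)}\I$. If
$\vartheta\in H_0^1(\om)$ and $0\le\vartheta\le1$, then \eqref{mom} with
$\vartheta\Phi_r$ gives
\begin{equation}\label{rad}
\frac1r\int_{B(x_0,r)}\vartheta E\le\int(E+|\Sigma|)|\na\vartheta|+CY .
\end{equation}
Let $r_0=ad(x_0)/10$ and $B=B(x_0,r_0)$. We claim that $\int_BE\le CYd(x_0)$. We may
assume that $\int_BE\ge C_*d(x_0)^2$, with $C_*$ as large as we wish. For
$x\in B(x_0,3r_0)$ we have $B\subset B(x,ad(x)/2)$. As $\varphi$ is bounded below on
$B_{a/2}$, we get $\tau(x)\ge2$ and $\chi(x)=1$. For $|z|\le a/10$ we have
$X_z^{-1}(B)\subset B(x_0,3r_0)$. So $\psi\ge\int_{B_{a/10}}\varphi>0$ on $B$. The
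claim follows from \eqref{rad} with $\vartheta=\psi$, and \eqref{psi}.

The claim holds for every centre. By covering,
$\int_{B(x_0,d(x_0)/2)}E\le CYd(x_0)$. Now use \eqref{rad} with a standard cutoff
that equals $1$ on $B(x_0,d(x_0)/4)$ and is supported in $B(x_0,d(x_0)/2)$. This
gives \eqref{M}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unif} in case {\rm(I)}]
Let $\lambda\ge1$, $N=6/(s_0-1)$ and $q=1+1/(2N)$. We split $\{|\u|>\lambda\}$ into
two parts. Where $\rho>|\u|^N$, we have $\rho|\u|^2\le\lambda^{-4}\rho^{s_0}$. By
\eqref{Ps}, this part contributes at most $CY^{s_0}\lambda^{-4}$ to $K$.

For the other part, let $w=\rho\mathbf 1_{\{|\u|>\lambda,\ \rho\le|\u|^N\}}$. Then
$w^q\le\lambda^{-3/2}\rho|\u|^2$. By \eqref{M} and H\"older's inequality,
\[
\int_{B(y,r)}w\le C\Lambda r^{1+2(1-1/q)}\quad(r\le d(y)/4),\qquad
\Lambda=(Y\lambda^{-3/2})^{1/q}.
\]
Choose balls $B_k=B(x_k,d(x_k)/10)$ of bounded overlap whose concentric halves cover
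$\om$. If $y\in\overline B_k$, then $B_k\subset B(y,d(y)/4)$. Since the exponent of
$r$ exceeds $1$, summing over dyadic annuli gives
$\int_{B_k}w(x)|x-y|^{-1}dx\le C\Lambda$. Let $\vartheta_k$ be a cutoff in $B_k$ that
equals $1$ on the half ball. Then
$|\vartheta_k\u|\le C\mathcal I|\na(\vartheta_k\u)|$. By \eqref{Schur} and Hardy's
inequality,
\[
\int w|\u|^2\le C\Lambda\sum_k\|\na(\vartheta_k\u)\|_2^2\le C\Lambda A^2 .
\]
Altogether,
\begin{equation}\label{tail}
\int_{\{|\u|>\lambda\}}\rho|\u|^2\le CY^{s_0}\lambda^{-4}
+CA^2(Y\lambda^{-3/2})^{1/q}.
\end{equation}
By \eqref{A}, $A^2\le C+C(m_1K)^{1/2}\le CY^{1/2}$. With $\lambda=Y^{2/5}$ we obtain
\[
K\le m_1Y^{4/5}+CY^{s_0-8/5}+CY^{1/2}Y^{2/5}\le CY^{9/10}.
\]
Now \eqref{Ps} gives $Y\le C$ and $\|P_\de\|_{s_0}\le C$. The right side of
\eqref{tail} is then at most $C/\lambda$, so $\int\rho|\u|^{5/2}\le C$. Hence
$\rho|\u|^2=\rho^{1/5}(\rho|\u|^{5/2})^{4/5}$ is bounded in $L^s$, where
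$1/s=1/(5s_0)+4/5<1$. So is $\rho|\u|\le\rho+\rho|\u|^2$.
\end{proof}

\subsection{Variable $H$}

\begin{proof}[Proof of Proposition \ref{unif} in case {\rm(II)}]
{\it Step 1. Slicing.}
Extend $\u$ by zero. Fix $i\in\{1,2,3\}$, $\lambda\ge1$ and $0<h\le d_0$, and put
\[
J=\Big\{t:\int_{\{x_i=t\}}|\na\u|^2>\lambda^2\Big\},\qquad
S=\{x\in\om:x_i\in J\}.
\]
Then $|J|\le A^2/\lambda^2$ and $|S|\le C|J|$. The two-dimensional Sobolev inequality
on the remaining planes gives
\begin{equation}\label{off}
\|\u\|_{L^r(\om\setminus S)}\le C_r\lambda\quad\text{for every }r<\infty .
\end{equation}
Use in \eqref{mom} the field
\[
\min\{1,(2d/h-1)_+\}\;|J\cap(-\infty,x_i)|\;\mathbf e_i .
\]
By \eqref{CS} and $N_h\le CY$, we have
$\int_{\{h/2<d<h\}}|\T\na d|\le Ch^{-\alpha/2}Y$. With \eqref{Sig} and
$1+\alpha/2=27/20$, we obtain
\begin{equation}\label{on}
\int_{S\cap\{d\ge h\}}\rho u_i^2\le C|S|^{1/12}Y^{1/2}+C|J|h^{-27/20}Y .
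\end{equation}
By \eqref{int} and \eqref{off},
$\int_{\om\setminus S}\rho|\u|^2\le C_\eta Y^\eta\lambda^2$ for every $\eta>0$. Take
$\lambda^2=(1+A)Y^{1/2}h^{-27/40}$ and sum over $i$:
\[
\int_{\{d\ge h\}}\rho|\u|^2\le C_\eta(1+A)Y^{1/2+\eta}h^{-27/40}.
\]
Since $\alpha>27/40$, summation over $h=2^{-k}d_0$ gives
\begin{equation}\label{K}
K\le C_\eta(1+A)Y^{1/2+\eta}.
\end{equation}

{\it Step 2. The work of the force.}
Let $h=d_0Y^{-7/5}$. By \eqref{N}, $N_h\le CY^{29/50}$. Since $\ga\ge6/5$, this gives
$\|\rho\|_{L^{6/5}(\{d<h\})}\le CY^{29/60}$. Therefore
\[
\int\rho|\u|\le(m_1h^{-\alpha}K)^{1/2}+\|\rho\|_{L^{6/5}(\{d<h\})}\|\u\|_6
\le CY^{99/100}+CAY^{29/60}.
\]
By \eqref{A}, $A^2\le CY^{99/100}$. Insert this in \eqref{K} with $\eta=10^{-3}$ to
get $K\le CY^{996/1000}$. Now \eqref{Ps} gives $Y\le C$ and
$\|P_\de\|_{s_0}\le C$. Thus $\rho$ is bounded in $L^{\ga s_0}$ with $\ga s_0>6/5$,
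and $\rho\u$ is bounded in $L^s$ for some $s>1$. The bound on $c$ is \eqref{Sig}.

{\it Step 3. The convective term.}
Let $G\subset\{d\ge h\}$ be measurable, with $h>0$ fixed. By \eqref{off} with $r=24$,
\eqref{on} and $Y\le C$,
\[
\int_G\rho|\u|^2\le C\lambda^2|G|^{1/12}+C(h)\lambda^{-1/6}\qquad(\lambda\ge1).
\]
The choice $\lambda=(|\om|/|G|)^{1/26}$ gives $\int_G\rho|\u|^2\le C(h)|G|^{1/156}$.
So $\rho|\u|^2$ is bounded in $L^{s_0}_{loc}(\om)$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{iso}}

Let $\de_n\to0$ and take the solutions of Theorem \ref{dethm}. By Proposition
\ref{unif}, Lemma \ref{comp}(b) applies. The limit satisfies all of Definition
\ref{def} except possibly \eqref{en}. The left side of \eqref{en} is weakly lower
semicontinuous, because $\lambda_1+\lambda_2>0$. The right side converges, because
$\rho_n\u_n\to\rho\u$ in $L^1$. Hence \eqref{en} holds.

We have $\rho\in L^{\ga s_0}$. By \eqref{ph2}, $c\in W^{2,p}$ with
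$p=2\ga s_0/(\ga s_0+1)>2\ga/(\ga+1)$. In case (I), $c=c_0$, and
$\rho|\u|^2\in L^s(\om)$ by Fatou's lemma. This proves Theorem \ref{main}. Theorem
\ref{iso} is case (I) with $\ga=1$ and $m_2=0$. \qed

\section{Appendix}

\begin{proof}[\bf Proof of Lemma \ref{MA}]
We use the following special case of \cite[Theorem 7.1]{CNS}. Let $B=B_{R'}$, and let
$g\in C^\infty(\overline B\times\R^3)$ satisfy $0<g\le1$, so that
$\frac12(|y|^2-R'^2)$ is a subsolution. Then the problem $\det\na^2v=g(y,\na v)$ in
$B$, $v=0$ on $\partial B$, has a strictly convex solution
$v\in C^\infty(\overline B)$.

Choose $k\in C^\infty(\R^3)$ with $0<k\le1$, $k=1$ on $G$ and
$\int_{\R^3}k\le2|G|$. Solve
\[
\det\na^2v=k(y+\na v(y))\ \text{ in }B_{3R},\qquad v=0\ \text{ on }\partial B_{3R}.
\]
The map $\Gamma(y)=y+\na v(y)$ is injective and has Jacobian at least $1$. Hence
\[
|\na v(B_{3R})|=\int_{B_{3R}}k(\Gamma(y))\,dy\le2|G| .
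\]
By convexity, $\na v(B_{3R})$ contains the ball of radius $\sup|v|/(6R)$ about the
origin, and $|\na v|\le\sup|v|/R$ on $\overline B_{2R}$. So
$|\na v|\le C_0|G|^{1/3}$ on $\overline B_{2R}$.

If $C_0|G|^{1/3}\ge R$, the field $\Phi(x)=x$ has the required properties. Otherwise
$\Gamma(\overline B_{2R})\supset\overline B_R$, by Brouwer's theorem applied to
$y\mapsto x-\na v(y)$. Put $\Phi=\na v\circ\Gamma^{-1}$. Then
$\na\Phi=\na^2v(\I+\na^2v)^{-1}$, evaluated at $\Gamma^{-1}(x)$, is symmetric and
lies between $0$ and $\I$. For $x\in G$ we have $\det\na^2v=1$ at $\Gamma^{-1}(x)$.
So $\na^2v$ has an eigenvalue at least $1$ there, and $\div\Phi(x)\ge1/2$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{comp}]
We pass to subsequences without comment. Egorov's theorem gives the following rule.
\begin{quote}
$(*)$ If $a_n\to a$ a.e., $b_n\wto b$ in $L^1$, and $a_nb_n$ is bounded in $L^r$ for
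some $r>1$, then $a_nb_n\wto ab$.
\end{quote}

{\it Step 1. Weak limits.}
The densities are bounded in $L^{\ga s}$. We may assume that $\u_n$, $c_n$,
$\na c_n$ and $\mu_n-(\mu_n)_\om$ converge a.e. By \eqref{GN}, $\Sc(c_n)\to\Sc(c)$ in
$L^r$ for $r<s$. In (a), $\eps_n\na\rho_n\to0$ in $L^2$, by \eqref{epsb}. By $(*)$,
\[
\j_n\wto\rho\u,\qquad c_n\j_n\wto\rho c\u,\qquad\rho_nc_n\wto\rho c,\qquad
\u_n\otimes\j_n\wto\rho\u\otimes\u\ \text{ locally}.
\]
This gives the mass constraints, the first and third equations of \eqref{sys}, and
the momentum equation with pressure $\overline P$. In (b), $\de_n\rho_n^\beta$ is
bounded in $L^s$ and tends to zero in measure, so it tends to zero in $L^1$.

{\it Step 2. The effective viscous flux.}
Let $T_k(z)=kT(z/k)$, where $T$ is smooth and concave, $T(z)=z$ for $z\le1$, and
$T(z)=2$ for $z\ge3$. Put $\Psi_n=\na\Delta^{-1}(\mathbf 1_\om T_k(\rho_n))$. These
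fields converge uniformly in $\om$, and weakly in every $W^{1,r}(\om)$, to
$\Psi=\na\Delta^{-1}(\mathbf 1_\om\overline{T_k})$. Suppose that $V_n\wto V$ and that
$\div V_n$ is bounded, both in $L^s_{loc}$. Integration by parts then shows that
$V_n\cdot\na\Psi_n^i\to V\cdot\na\Psi^i$ in $\mathcal D'(\om)$.

Apply this to the rows of $\u_n\otimes\j_n+P_n\I-\Sn(\u_n)-\Sc(c_n)$, and also to
$\j_n$. The second application and $(*)$ show that the convective term passes to the
limit by itself. So does the capillary term, by strong convergence. Since
$\na\Psi_n$ is symmetric,
\[
\Sn(\u_n):\na\Psi_n=(2\lambda_1+\lambda_2)T_k(\rho_n)\div\u_n
+2\lambda_1\partial_i\big(u_n^j\partial_j\Psi_n^i-u_n^i\div\Psi_n\big),
\]
and the last term also passes to the limit. We are left with
\begin{equation}\label{flux}
\overline{PT_k}-\overline P\;\overline{T_k}
=(2\lambda_1+\lambda_2)\big(\overline{T_k\div\u}-\overline{T_k}\div\u\big)
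\quad\text{a.e.\ in }\om .
\end{equation}

{\it Step 3. The variance is integrable.}
Let $\nu_x$ be the Young measure of $\rho_n$. Let $V(x)\in[0,\infty]$ be its
variance, and let $V_k(x)$ be the variance of $T_k$ under $\nu_x$. Then $V_k\le V$
and $V_k\to V$, because $T_k$ is $1$-Lipschitz and increases to the identity. The
left side of \eqref{flux} equals
\[
\frac12\iint(p_x(z)-p_x(y))(T_k(z)-T_k(y))\,d\nu_x(z)\,d\nu_x(y),
\]
where $p_x(z)=(\ga-1)z^\ga+H(c(x))z$, with $\de z^\beta$ added in (a). The integrand
is at least $C^{-1}|T_k(z)-T_k(y)|^{\ga+1}$. For $\ga>1$ this uses $H\ge0$, and for
$\ga=1$ it uses that $H$ is a positive constant. By Jensen's inequality,
\begin{equation}\label{var}
\Big(\int V_k\Big)^{(\ga+1)/2}\le
C\int\big(\overline{T_k\div\u}-\overline{T_k}\div\u\big)
\le C\Big(\int V_k\Big)^{1/2}.
\end{equation}
Hence $V\in L^1(\om)$, by Fatou's lemma.

{\it Step 4. Renormalization.}
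We use the lemma of DiPerna and Lions \cite{DL}. If $v\in L^2$, $g\in L^1$,
$\u\in H^1$ and $\div(v\u)=g$ in $\R^3$, then
$\div(b(v)\u)+(vb'(v)-b(v))\div\u=b'(v)g$ for $b$ as in Definition \ref{def}. In (a)
we have $\rho\in L^2$, and \eqref{ren} follows at once.

In (b), passing to the limit in \eqref{ren} for $T_k(\rho_n)$ gives
$\div(\overline{T_k}\u)=g_k$, where $g_k$ is the weak limit of
$(T_k(\rho_n)-\rho_nT_k'(\rho_n))\div\u_n$. Let $b'=0$ on $[M,\infty)$. Since
$0\le T_k(z)-zT_k'(z)\le2k\mathbf 1_{\{z\ge k\}}$,
\[
\int|b'(\overline{T_k})g_k|\le
C\Big(\int_{\{\overline{T_k}\le M\}}k^2\nu_x([k,\infty))\,dx\Big)^{1/2}.
\]
For $k\ge2M$, the integrand is at most $4V_k\le4V$ on the set of integration, by
Chebyshev's inequality. It tends to zero a.e., since $\nu_x$ has a finite second
moment. So the right side tends to zero. Apply the lemma to $v=\overline{T_k}$ and
let $k\to\infty$. As $\overline{T_k}\to\rho$ a.e., we obtain \eqref{ren}.

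{\it Step 5. Strong convergence of the density.}
We have $\int\overline{T_k\div\u}\le0$, by \eqref{mono} in (a) and by \eqref{zero} in
(b). Also $\int T_k(\rho)\div\u=0$, by Step 4 and \eqref{zero}. So \eqref{var} gives
\[
\Big(\int V_k\Big)^{(\ga+1)/2}\le C\int\big(T_k(\rho)-\overline{T_k}\big)\div\u .
\]
Now $|T_k(\rho)-\overline{T_k}|\le V^{1/2}\in L^2$, and
$T_k(\rho)-\overline{T_k}\to0$ a.e. By dominated convergence, $V=0$. Thus
$\rho_n\to\rho$ a.e.\ and in $L^1$. Consequently $\rho_n\u_n\to\rho\u$ in $L^1$,
$\mathcal L(\rho_n)\to\mathcal L(\rho)$, and $\overline P$ is the pressure of the
limit.

{\it Step 6. The singular term.}
In case (I) there is nothing more to prove. In case (II), let $F_n'$ be
$F'_{\eps_n}$ in (a) and $F'$ in (b), and put $z_n=\mu_n-F_n'(c_n)$. Then
$\int\rho_nz_n^2\le C\mathcal L(\rho_n)$. By Fatou's lemma,
\begin{equation}\label{fin}
\liminf|z_n|<\infty\quad\text{a.e.\ on }\{\rho>0\}.
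\end{equation}
Suppose that $(\mu_n)_\om\to+\infty$. Then $\mu_n\to+\infty$ a.e., and \eqref{fin}
forces $c\ge1$ a.e.\ on $\{\rho>0\}$. This contradicts $m_2<m_1$. The limit $-\infty$
is excluded in the same way. So $\mu_n\to\mu$ weakly in $H^1$ and a.e. At a point
where $|c|\ge1$ we have $|F_n'(c_n)|\to\infty$. Hence \eqref{fin} gives $|c|<1$ and
$z_n\to\mu-F'(c)$ a.e.\ on $\{\rho>0\}$.

Now $\sqrt{\rho_n}\to\sqrt\rho$ in $L^2$. The functions $\sqrt{\rho_n}z_n$ converge
weakly in $L^2$, and their limit equals $\sqrt\rho\,(\mu-F'(c))$ on $\{\rho>0\}$.
Therefore $\rho_nz_n\wto\rho(\mu-F'(c))$ in $L^1$. This gives the last equation of
\eqref{sys}, and Fatou's lemma gives \eqref{ph2}. As $\rho\in L^{6/5}$, both
$\rho\mu$ and $\rho F'(c)$ are integrable.

Finally, $\Delta c=0$ a.e.\ on $\{|c|\ge1\}$, because $\rho=0$ a.e.\ there. Testing
with $(|c|-1)_+\operatorname{sgn}c$ shows that $(|c|-1)_+$ is constant. It vanishes
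on $\{\rho>0\}$, so $|c|\le1$ a.e.\ in $\om$.
\end{proof}

\end{document}
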